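\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\parallel}

\begin{document}

\title[The $(\log t)^{2/3}$ Law for Driven Lattice Gases]
{The $(\log t)^{2/3}$ Law for Two-Dimensional Driven Lattice Gases and Their Scaling Limits}
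\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study conservative lattice gases on $\Z^2$ with finite-range rates, a bounded number of particles per site and a product invariant measure, at a fixed strength of the asymmetry. The diffusivity of such a system is predicted to grow like $(\log t)^{2/3}$ whenever the second derivative of the flux does not vanish. Beyond the simple exclusion process, the known bounds, for speed-change exclusion, only place the exponent between $1/2$ and $1$. Our first main result proves the prediction for all these systems, with upper and lower bounds that match up to a constant at every large time. Our second main result assumes that the transverse current satisfies the gradient condition. It gives the exact constant and shows that the density fluctuations converge, in an anisotropic superdiffusive scaling, to the stochastic heat equation. This covers the gradient partial exclusion processes driven along a lattice axis.
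\end{abstract}

\maketitle

\section{Introduction}
A driven diffusive system with one conserved density is commonly modelled by the equation
\[
\partial_t u+\nabla\cdot j(u)=\Delta u+\sqrt2\,\nabla\cdot\dot W,
\]
where $j$ is the macroscopic flux and $\dot W$ is a vector of space-time white noises. Keeping only the quadratic part of $j$ gives the stochastic Burgers equation (SBE), for which dimension two is critical. In 1985, van Beijeren, Kutner and Spohn \cite{BKS} predicted that in this dimension the diffusivity diverges like $(\log t)^{2/3}$. The law should be universal, in that it should hold for any microscopic dynamics with $j''(\rho)\neq0$.

For the asymmetric simple exclusion process (ASEP), Landim, Quastel, Salmhofer and Yau \cite{LQSY} proved superdiffusivity. Yau \cite{Yau} then obtained the exponent $2/3$ at density $1/2$, in the sense of Laplace transforms. For the regularized SBE, the exponent was obtained in \cite{DH}. Cannizzaro, Moulard and Toninelli \cite{CMT} found the exact constant and a Gaussian limit, and \cite{CKM} extends their result to equations with a general nonlinearity. Very recently, Moulard \cite{Mou} proved a superdiffusive invariance principle for the two-dimensional ASEP.

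Much less is known about universality among particle systems. Quastel and Valk\'o \cite{QV} considered speed-change exclusion processes that preserve the Bernoulli measures. For the Laplace transform of the diffusivity they proved
\[
C^{-1}|\log\lambda|^{1/2}\le\widehat D(\lambda)\le C|\log\lambda|,
\]
and they left the order $|\log\lambda|^{2/3}$ and the Gaussian limit open. To our knowledge, these are still the best bounds for that class.

In this paper we prove the $(\log t)^{2/3}$ law for every locally irreducible finite-range lattice gas with bounded occupation numbers and a product invariant measure. Under a gradient condition in the transverse direction, we also find the constant and the scaling limit.

We start from the idea of Gon\c{c}alves, Hayashi and Sasada \cite{GHS}, who studied weakly asymmetric partial exclusion processes on $\Z$. By an expansion in an orthonormal product basis, they showed that invariance of a product measure is a gradient condition. They then used the second-order Boltzmann--Gibbs principle of \cite{GJ} to reduce the current to a Burgers nonlinearity. We carry out both steps in two dimensions and at fixed asymmetry, for polynomials in the density field of degree up to order $\log\log t$. The right polynomials are the Taylor coefficients of local equilibrium measures, parametrized by the density. On them the generator acts as that of the SBE, up to errors that we can control.

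The Burgers generator is then treated with a corrector that follows the recursion of \cite{Yau}, the self-consistent ansatz of \cite{CGT} and the separation of momentum scales in \cite{CMT}. We claim no novelty for this scheme, but we prove the version that we need. What is new here is the reduction of a general lattice gas to it.

\subsection*{Organization of the Paper}
Section \ref{sec:model} describes the model and states the results. Section \ref{sec:gradient} derives an exact formula for the action of the generator on local equilibria. Section \ref{sec:BG} proves the Boltzmann--Gibbs principle and the reduction to the Burgers generator. The corrector is built in Section \ref{sec:corrector}. The diffusivity is estimated in Section \ref{sec:diff}, and the limit of the fluctuation field is identified in Section \ref{sec:limit}.

\subsection*{Notation}
The letter $C$ denotes positive constants that may change from line to line. They never depend on the time $t$ or on the degree $n$. We write $\tau_x$ for shifts and $e_1,e_2$ for the coordinate vectors. The Fourier transform is $\hat f(k)=\sum_xe^{-ik\cdot x}f(x)$, and each integral over a two-dimensional momentum carries the factor $(2\pi)^{-2}$.

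\section{Model and Result}\label{sec:model}
Let $\kappa\ge1$, $\mathscr X=\{0,\dots,\kappa\}^{\Z^2}$ and $\Lambda=\{-R,\dots,R\}^2$ with $R\ge1$. For configurations $\zeta,\xi$ in $\Lambda$, let $c(\zeta,\xi)\ge0$ be a rate that vanishes unless $\zeta$ and $\xi$ contain the same number of particles. For local $F$, set
\[
L_0F(\eta)=\sum_\xi c(\eta_\Lambda,\xi)\big(F(\xi\eta_{\Lambda^c})-F(\eta)\big),\qquad L=\sum_{x\in\Z^2}L_x,
\]
where $L_x$ is the translate of $L_0$ to $x+\Lambda$. The closure of $L$ generates a Markov process $\eta(t)$ with semigroup $P_t$; see \cite[Theorem I.3.9]{Lig}.

\begin{assumption}\label{ass}
\leavevmode
\begin{itemize}
\item[(i)] There is a strictly positive probability $\mu$ on $\{0,\dots,\kappa\}$ such that $\mu^{\otimes\Z^2}$ is invariant.
\item[(ii)] Every jump of a particle between the origin and a neighbouring site, to a site that is not full, is a composition of transitions of positive rate and reversals of such transitions, all inside one fixed finite box.
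\end{itemize}
\end{assumption}

For $\rho\in(0,\kappa)$, let $\mu_\rho$ be the exponential tilt of $\mu$ with mean $\rho$, and let $\chi=\chi(\rho)$ be its variance. The product measure $\nu_\rho=\mu_\rho^{\otimes\Z^2}$ is invariant by Lemma \ref{lem:gradient} below, and we write $E_\rho$ for its expectation. The displacement in a transition, the current and the flux are
\[
\mathsf d(\zeta,\xi)=\sum_{y\in\Lambda}y(\xi_y-\zeta_y),\qquad W(\eta)=\sum_\xi c(\eta_\Lambda,\xi)\mathsf d(\eta_\Lambda,\xi),\qquad j(\rho)=E_\rho[W].
\]

Throughout, we impose Assumption \ref{ass}, fix $\rho$ with $j''(\rho)\ne0$, and start the process from $\nu_\rho$. We put
\[
v=j'(\rho),\qquad b=\sqrt\chi\,|j''(\rho)|,\qquad e_\pl=j''(\rho)/|j''(\rho)|,
\]
and choose a unit vector $e_\perp$ orthogonal to $e_\pl$. The coordinates of a vector $k$ in this frame are $k^\pl$ and $k^\perp$.

\subsection{Main Result 1: Order of the Diffusivity}
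The two-point function and the diffusivity matrix are
\[
S(x,t)=\mathrm{Cov}(\eta_x(t),\eta_0(0)),\qquad D(t)=\frac1{2\chi t}\sum_x(x-vt)\otimes(x-vt)\,S(x,t).
\]

\begin{theorem}\label{thm:order}
There are constants $C$ and $t_0$ such that, for all $t\ge t_0$ and $\theta\in\R^2\setminus\{0\}$,
\[
C^{-1}\le\frac{\theta\cdot D(t)\theta}{|\theta|^2+(\log t)^{2/3}\,(\theta\cdot j''(\rho))^2}\le C.
\]
\end{theorem}

\begin{remark}
The models of \cite{QV} satisfy Assumption \ref{ass} with $\kappa=1$. Integrating in time gives the order $|\log\lambda|^{2/3}$, which is prediction (d) in \cite[Section 2]{QV}. Note also that $j''$ is a rational function of the fugacity and that $j$ vanishes at $0$ and $\kappa$. Hence, unless $j\equiv0$, the theorem applies at all but finitely many densities.
\end{remark}

\subsection{Main Result 2: Exact Constant and Scaling Limit}
\begin{definition}
A local function is a \emph{gradient} if it equals $\sum_{i=1,2}(\tau_{e_i}h_i-h_i)$ with local $h_1,h_2$. The process is \emph{transversally gradient} if $e_\perp\cdot W$ is a gradient.
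\end{definition}

For every process, gradient or not, define
\begin{equation}\label{eq:constants}
D_\perp=\frac1{2\chi}E_\rho\Big[\sum_\xi c(\eta_\Lambda,\xi)\big(e_\perp\cdot\mathsf d(\eta_\Lambda,\xi)\big)^2\Big],\qquad
D_\pl(t)=\bigg(\frac{3\chi|j''(\rho)|^2}{32\pi\sqrt{D_\perp}}\,\log t\bigg)^{2/3}.
\end{equation}
Assumption \ref{ass}(ii) gives $D_\perp>0$. Let $M_t$ be the matrix that multiplies $e_\pl$ by $\sqrt{tD_\pl(t)}$ and $e_\perp$ by $\sqrt{tD_\perp}$. The fluctuation field acts on real Schwartz functions by
\[
\mathcal Y^t_s(\varphi)=\frac1{\sqrt{\chi\det M_t}}\sum_x\varphi\big(M_t^{-1}(x-vts)\big)\big(\eta_x(ts)-\rho\big).
\]

\begin{theorem}\label{thm:limit}
Assume that the process is transversally gradient. Then the following hold as $t\to\infty$.
\begin{itemize}
\item[(i)] Uniformly over unit vectors $\theta$,
\[
\theta\cdot D(t)\theta=(1+o(1))\big(D_\pl(t)(\theta^\pl)^2+D_\perp(\theta^\perp)^2\big).
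\]
\item[(ii)] The finite-dimensional distributions of $\mathcal Y^t$ converge to those of the solution of
\[
\partial_s\mathcal Y=\Delta\mathcal Y+\sqrt2\,\nabla\cdot\dot W
\]
started from its invariant standard white noise.
\end{itemize}
\end{theorem}

\begin{example}[Partial exclusion]
Let $a(0)=0$ and $0<a(l)<a(\kappa)$ for $0<l<\kappa$, with $a(\kappa)>0$. Let a particle jump from $x$ to a neighbour $x+e$ at rate
\[
p_e\,a(\eta_x)\big(a(\kappa)-a(\eta_{x+e})\big),\qquad p_e\ge0,\quad p_e+p_{-e}>0.
\]
Along each row and column this is the gradient process of \cite{GHS}, so Assumption \ref{ass} holds. The flux is $j=J\sum_ep_ee$, where $J(\rho)=E_\rho[a(\eta_0)]\,(a(\kappa)-E_\rho[a(\eta_0)])$. Theorem \ref{thm:order} applies to every non-zero drift when $J''(\rho)\neq0$. If $p_{e_2}=p_{-e_2}=1/2$, the vertical current is $\frac12a(\kappa)(a(\eta_0)-a(\eta_{e_2}))$, so Theorem \ref{thm:limit} also applies. Then $D_\perp=J/(2\chi)$ is the coefficient in the Einstein relation of \cite{GHS}. The function $a$ need not be monotone.
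\end{example}

\begin{remark}
No gradient condition is imposed in the direction $e_\pl$. If the transverse current is not a gradient, one expects Theorem \ref{thm:limit} to hold with a Green--Kubo correction to $D_\perp$. We do not prove this, and we do not prove tightness in path space. For ASEP itself we make no claim of priority over \cite{Yau,Mou}, whose results are not used below.
\end{remark}

\section{The Gradient Condition and Local Equilibria}\label{sec:gradient}
We work in complex $L^2(\nu_\rho)$. Choose a real orthonormal basis $\phi_0,\dots,\phi_\kappa$ of $L^2(\mu_\rho)$ with $\phi_0=1$ and $\phi_1(l)=(l-\rho)/\sqrt\chi$. A \emph{monomial} of degree $n$ is a product of factors $\phi_{a_x}(\eta_x)$, $a_x\ge1$, over $n$ distinct sites. The monomials form an orthonormal basis of $L^2(\nu_\rho)$. Let $Q$ be the orthogonal projection that removes the monomials $1$ and $\phi_1(\eta_x)$, $x\in\Z^2$.

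A \emph{contact monomial} is one that has a factor with $a_x\ge2$, or has two factors in a common translate of $\Lambda$. Let $\cK$ be their closed span. If $w$ is supported in $\Lambda$, then $Qw\in\cK$. In the transversally gradient case we enlarge $\Lambda$ beforehand, so that it supports $h_i$ and $\tau_{e_i}h_i$.

Let $\hat L=\sum_x\hat L_x$ be the generator with the reversed rates
\[
\hat c(\xi,\zeta)=c(\zeta,\xi)\,\mu^{\otimes\Lambda}(\zeta)/\mu^{\otimes\Lambda}(\xi).
\]
The adjoint of $L_0$ is $\hat L_0+\psi$, where $\psi=L_0^*1$. By conservation of particles, $\psi$ does not depend on $\rho$. The next lemma uses the argument of \cite{GHS}, which goes back to \cite{Sas}. For $\kappa=1$ it is stated in \cite{QV}.

\begin{lemma}\label{lem:gradient}
The measure $\nu_\rho$ is invariant if and only if $\psi$ is a gradient. In that case all the measures $\nu_\rho$ are invariant, $\langle LF,G\rangle=\langle F,\hat LG\rangle$ for local $F$ and $G$, and $\hat L$ satisfies Assumption \ref{ass} with flux $-j$ and the same $D_\perp$.
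\end{lemma}
\begin{proof}
The function $\psi$ has mean zero, and invariance means that $\sum_x\langle\tau_x\psi,F\rangle=0$ for every monomial $F$. In other words, the coefficients of $\psi$ sum to zero over each translation class of monomials. This holds exactly when $\psi$ is a gradient, a property that does not involve $\rho$. Moreover,
\[
\langle LF,G\rangle=\langle F,\hat LG\rangle+\sum_x\langle\tau_x\psi,\bar FG\rangle,
\]
and the last sum vanishes. Finally, reversing a transition preserves its stationary frequency and changes the sign of its displacement.
\end{proof}

Let $\cE(F)=-\mathrm{Re}\langle F,LF\rangle$ be the Dirichlet form. Let $\Pi_x$ be the conditional expectation given the configuration outside $x+\Lambda$ and the number of particles inside. By Assumption \ref{ass}(ii), any rearrangement of the particles in $x+\Lambda$ is a composition of boundedly many nearby transitions or their reversals. Hence
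\begin{equation}\label{eq:poincare}
\sum_x\|F-\Pi_xF\|^2\le C\cE(F).
\end{equation}

We now turn to local equilibria. For small $s$,
\[
\mathfrak e(s):=\frac{d\mu_{\rho+\sqrt\chi s}}{d\mu_\rho}=\sum_{l\ge0}s^l\mathfrak e_l,\qquad \mathfrak e_0=1,\quad\mathfrak e_1=\phi_1,\quad\|\mathfrak e_l\|_\infty\le C^l.
\]
Since $\mathfrak e(s)$ has inner products $1$ and $s$ with $\phi_0$ and $\phi_1$, the coefficients $\mathfrak e_l$ with $l\ge2$ lie in the span of $\phi_2,\dots,\phi_\kappa$. This is the reason for using the density as the parameter. For small, finitely supported $z:\Z^2\to\R$, put
\[
\cR^A_z=\prod_{x\in A}\mathfrak e(z_x)(\eta_x),\qquad \cR_z=\cR_z^{\Z^2}.
\]

\begin{proposition}\label{prop:exact}
We have
\begin{equation}\label{eq:exact}
L\cR_z=\sum_y\dot z_y\,\partial_{z_y}\cR_z+\sum_x\tau_x\big[\mathsf r(\tau_xz)\big]\,\cR_z^{(x+\Lambda)^c},
\end{equation}
where $\mathsf r$ and $\dot z$ have the following properties.
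\begin{itemize}
\item[(a)] The function $\mathsf r(z)$ belongs to $\cK$ and is supported in $\Lambda$. It is analytic in $z|_\Lambda$ and vanishes when $z|_\Lambda$ is constant. Its linear part is $QL_0\sum_{y\in\Lambda}z_y\phi_1(\eta_y)$.
\item[(b)] The field $\dot z$ is analytic in $z$ and vanishes at $z=0$. Its part of degree $p$ has Fourier transform $\int_{k_1+\dots+k_p=K}\omega_p(k)\prod_i\hat z(k_i)$, where $|\omega_p|\le C^p|K|$ and
\begin{align*}
\omega_1(k)&=iv\cdot k-D_\perp(k^\perp)^2+O(|k||k^\pl|+|k|^3),\\
\omega_2(k_1,k_2)&=\tfrac{ib}2K^\pl+O\big(|K|(|k_1|+|k_2|)\big).
\end{align*}
\end{itemize}
\end{proposition}
\begin{proof}
The families $(\cR^\Lambda_z,\partial_{z_y}\cR_z^\Lambda)_{y\in\Lambda}$ and $(1,\phi_1(\eta_y)-z_y)_{y\in\Lambda}$ are biorthogonal. Thus $L_0\cR_z^\Lambda$ is uniquely a linear combination of the first family plus a remainder $\mathsf r(z)$ orthogonal to the second. In particular $\mathsf r(z)=Q\mathsf r(z)$. If $z|_\Lambda$ is constant, then $\cR_z^\Lambda$ is a function of the number of particles, so $L_0\cR_z^\Lambda=0$. This gives (a).

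Summing the translates gives \eqref{eq:exact}, up to a scalar multiple of $\cR_z$. That multiple vanishes, because $L\cR_z$ and both sums in \eqref{eq:exact} have mean zero. Take the inner product with $\phi_1(\eta_y)$ and use Lemma \ref{lem:gradient}. This yields
\[
\dot z_y=\sum_x\mathsf b_{y-x}(\tau_xz),\qquad\mathsf b_y(z)=E_\rho\big[\cR_z^\Lambda\,\hat L_0\phi_1(\eta_y)\big].
\]
Conservation of particles gives $\sum_y\mathsf b_y=0$. Therefore
\[
\omega_p(k)=\sum_{y\in\Lambda}(e^{-iK\cdot y}-1)\,\mathsf b_y^{(p)}(e^{ik_1\cdot},\dots,e^{ik_p\cdot}),
\]
where $\mathsf b_y^{(p)}$ is the symmetric $p$-linear form in the Taylor series of $\mathsf b_y$. When $z|_\Lambda\equiv s$ we have $\sum_yy\,\mathsf b_y=-j(\rho+\sqrt\chi s)/\sqrt\chi$. This proves (b), except for the quadratic term of $\omega_1$. That term is real, since $\omega_1(-k)=\overline{\omega_1(k)}$. The identity $\cE(\sum_yz_y\phi_1(\eta_y))=-\int\mathrm{Re}\,\omega_1|\hat z|^2$ shows that it equals $-(2\chi)^{-1}E_\rho[\sum_\xi c\,(k\cdot\mathsf d)^2]$, as required.
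\end{proof}

\section{The Boltzmann--Gibbs Principle}\label{sec:BG}
\subsection{Preliminaries}
From now on $t$ is large, and
\[
m=\lceil\log\log t\rceil,\qquad\delta=e^{-m^2},\qquad\lambda=\delta/t.
\]
All degrees $n$ will be at most $20m$. We write $\eps$ for any quantity bounded by $C\delta^{1/C}$. Such a quantity absorbs factors $(Cn)^{Cn}(\log t)^C$. Define
\[
\|G\|_1^2=\cE(G)+\lambda\|QG\|^2,\qquad\|F\|_{-1}=\sup\{|\langle G,F\rangle|:G\text{ local},\ \|G\|_1\le1\}.
\]

A \emph{kernel} is an element $f$ of $\ell^2((\Z^2)^n)$, with norm $\|f\|^2=n!\int|\hat f|^2$. For $k=(k_1,\dots,k_n)$ we write $|k|^2=\sum_i|k_i|^2$, and similarly $|k^\pl|^2$ and $|k^\perp|^2$. Inserting in the integral the weights
\[
|k|^2,\qquad|k^\pl|^2,\qquad(\lambda\mathbf 1_{n\ge2}+|k|^2)^{-1}
\]
defines $\|f\|_\nabla^2$, $\|f\|_\pl^2$ and $\|f\|_{-1}^2$, respectively. Let $\cF_n$ be the space of symmetric kernels.

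We say that some variables of $f$ are \emph{tied} if their differences are constant on the support of $f$. Then $|\hat f|$ depends on their momenta only through the sum. Integrating over the remaining momenta gives
\begin{equation}\label{eq:tied}
\|f\|_{-1}^2\le
\begin{cases}
C\log t\,\|f\|^2&\text{if two variables are tied},\\
C\|f\|^2&\text{if three variables are tied}.
\end{cases}
\end{equation}

Let $\cS$ be the set of $n$-tuples of distinct sites. For $a\in\{1,\dots,\kappa\}^n$, put
\[
I_a(f)=\sum_{x\in\cS}f(x)\prod_i\phi_{a_i}(\eta_{x_i}),
\]
and write $I$ when all $a_i=1$. The next lemma is a version, with labels, of the comparison with free particles in \cite{LY,LQSY}.

\begin{lemma}\label{lem:free}
We have $\|I_a(f)\|_{-1}\le Cn^3\|f\mathbf 1_\cS\|_{-1}$.
\end{lemma}
\begin{proof}
For local $G$ and $x\in\cS$, set $g(x)=\langle G,\prod_i\phi_{a_i}(\eta_{x_i})\rangle$. Each monomial occurs at most $n!$ times, so $\sum_\cS|g|^2\le n!\|QG\|^2$ if $n\ge2$. By Plancherel's identity, it suffices to extend $g$ to $(\Z^2)^n$ in such a way that
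\begin{equation}\label{eq:extension}
\sum_x|g(x)|^2\le3\sum_{x\in\cS}|g(x)|^2,\qquad\sum_{|x-x'|=1}|g(x)-g(x')|^2\le Cn^5n!\,\cE(G).
\end{equation}

Let $\sigma_{u,u'}$ exchange $\eta_u$ and $\eta_{u'}$. Writing it as a product of nearest-neighbour exchanges and using \eqref{eq:poincare}, we get
\[
\sum_u\|G\circ\sigma_{u,u+w}-G\|^2\le C|w|^2\cE(G).
\]
Call $y,y'\in\cS$ \emph{disjoint} if they have no site in common. Put $\Delta(y,y')=|g(y)-g(y')|^2$ for such pairs, and $\Delta=0$ for all other pairs of $n$-tuples. If $y$ and $y+z$ are disjoint, we can pass from one to the other inside $\cS$ by moving one coordinate at a time. Each step is an exchange of two sites, and for fixed $z$ each intermediate tuple determines $y$. Hence
\begin{equation}\label{eq:shift}
\sum_y\Delta(y,y+z)\le Cn^4n!\,\cE(G)\qquad\text{if }\max_i|z_i|\le10n.
\end{equation}

Let $\zeta$ be uniform on $(\{-3n,\dots,3n\}^2)^n$. For any $x$ and any $y,y'\in\cS$, with probability at least $1/2$ the tuple $x+\zeta$ lies in $\cS$ and is disjoint from both $y$ and $y'$. Thus
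\begin{equation}\label{eq:third}
|g(y)-g(y')|^2\le4E\big[\Delta(y,x+\zeta)+\Delta(y',x+\zeta)\big].
\end{equation}
For $x\notin\cS$ define $g(x)=E[g(x+\zeta)\mid x+\zeta\in\cS]$. Jensen's inequality gives the first bound in \eqref{eq:extension}. It also bounds $|g(x)-g(x')|^2$ by a sum of four terms
\[
4E\big[|g(x+\zeta')-g(x'+\zeta'')|^2;\ x+\zeta'\in\cS,\ x'+\zeta''\in\cS\big],
\]
where each of $\zeta',\zeta''$ is either $0$ or an independent copy of $\zeta$. Apply \eqref{eq:third}, sum over $x$ using \eqref{eq:shift}, and sum over the $4n$ values of $x'-x$. This gives the second bound.
\end{proof}

Let $\mathcal C$ be the space of functions $w$ supported in $\Lambda$ with $\Pi_0w=0$. If $w\in\mathcal C$ and $F_x$ does not depend on the sites of $x+\Lambda$, then $\langle G,(\tau_xw)F_x\rangle=\langle G-\Pi_xG,(\tau_xw)F_x\rangle$. So \eqref{eq:poincare} gives
\begin{equation}\label{eq:local}
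\Big\|\sum_x(\tau_xw)F_x\Big\|_{-1}^2\le C\|w\|^2\sum_x\|F_x\|^2.
\end{equation}

\begin{lemma}\label{lem:algebra}
\leavevmode
\begin{itemize}
\item[(a)] For $a\ge2$, the function $\phi_a(\eta_0)$ is the sum of a function of $(\eta_0,\eta_{e_1})$ with zero conditional mean given $\eta_0+\eta_{e_1}$ and a combination of monomials of degree two on $\{0,e_1\}$.
\item[(b)] Let $w$ be supported in $\Lambda$ with $E_{\rho+\sqrt\chi s}[w]=\beta s^2+O(s^3)$. Then
\[
w=\beta\,\phi_1(\eta_0)\phi_1(\eta_{e_1})+w^0+w^3,
\]
where $w^0\in\mathcal C$ and $w^3$ is a combination of monomials in $\Lambda$ of degree at least three.
\end{itemize}
\end{lemma}
\begin{proof}
A function of two sites that is orthogonal to both spaces in (a) has the form $g(\eta_0)+g'(\eta_{e_1})$ and depends only on $\eta_0+\eta_{e_1}$. All increments of $g$ and $g'$ are then equal, so the function is affine. It is therefore orthogonal to $\phi_a(\eta_0)$, which proves (a).

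Modulo $\mathcal C$, we may permute the sites of a monomial within $\Lambda$. By (a), a monomial of degree one or two having a factor with $a\ge2$ may then be replaced by monomials of the next degree. Hence $w$ equals $w^0+w^3$ plus a combination of $1$, $\phi_1(\eta_0)$ and $\phi_1(\eta_0)\phi_1(\eta_{e_1})$. Under $\nu_{\rho+\sqrt\chi s}$ these five functions have means $0$, $O(s^3)$, $1$, $s$ and $s^2$. This identifies the coefficients.
\end{proof}

\begin{lemma}\label{lem:contact}
If $F\in\cK$ has degree at most $n$, then $\|F\|_{-1}\le(Cn)^{Cn}\sqrt{\log t}\,\|F\|$.
\end{lemma}
\begin{proof}
Suppose first that every monomial of $F$ has two factors in a common translate of $\Lambda$. List the sites of each monomial with such a pair first. Group the monomials by degree, labels and the displacement within the pair. Then $F$ is a sum of at most $C^n$ terms $I_a(f)$ with two tied variables, and we apply Lemma \ref{lem:free} and \eqref{eq:tied}.

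The remaining monomials sum to $\sum_{a\ge2}\sum_x\phi_a(\eta_x)F_{x,a}$, where $F_{x,a}$ does not depend on the sites of $x+\Lambda$ and $\sum\|F_{x,a}\|^2\le\|F\|^2$. Decompose $\phi_a$ by Lemma \ref{lem:algebra}(a). The first part is bounded by \eqref{eq:local}. The second part is of the type already treated. Its $L^2$-norm is at most $C\sqrt n\|F\|$, since each of its monomials arises from at most $n+1$ values of $x$.
\end{proof}

For a kernel $f$, define
\[
\Phi(f)=\sum_{x\in(\Z^2)^n}f(x)\prod_yl_y!\,\mathfrak e_{l_y}(\eta_y),\qquad l_y=\#\{i:x_i=y\}.
\]
This depends only on the symmetrization of $f$, and $\Phi(z^{\otimes n})/n!$ is the part of $\cR_z$ of degree $n$ in $z$. Splitting the sum according to the coincidences among the $x_i$ shows that $\|\Phi(f)\|\le(Cn)^{Cn}\|f\|$. Also $\Phi(f)-I(f)=\Phi(f\mathbf 1_{\cS^c})\in\cK$, and $\Phi(f)=Q\Phi(f)$ for $n\ge2$.

Call $f$ \emph{slow} if $\hat f$ is supported in $\{\max_i|k_i|\le\sqrt\delta\}$. By Fourier inversion in one variable, a slow kernel satisfies $|f(x)|^2\le C\delta\sum_{x_i}|f(x)|^2$. Consequently,
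\begin{equation}\label{eq:slow}
\|f\mathbf 1_B\|\le\eps\|f\|\qquad\text{if }\ B\subset\Big\{\min_{i\ne i'}|x_i-x_{i'}|\le C\Big\}.
\end{equation}
Moreover $\|f\|\le\|f\|_{-1}$. Split $f\mathbf 1_{\cS^c}$ into at most $n^2$ kernels with two tied variables. Then \eqref{eq:tied}, \eqref{eq:slow} and Lemmas \ref{lem:free} and \ref{lem:contact} give, for slow $f$ and any set $B$,
\begin{equation}\label{eq:Phi}
\|\Phi(f\mathbf 1_B)\|\le2\|f\|,\qquad\|\Phi(f)\|_{-1}\le Cn^3\|f\|_{-1}.
\end{equation}

\subsection{The Second-Order Principle}
Let $w$ be a mean-zero function supported in $\Lambda$, and let $g$ be a kernel in $n$ variables. Put
\[
\Psi[w,g]=\sum_x(\tau_xw)\,\Phi\big(g(x,\cdot)\mathbf 1_{((x+\Lambda)^c)^{n-1}}\big).
\]
Each monomial arises from at most $Cn$ values of $x$, so $\|\Psi[w,g]\|\le(Cn)^{Cn}\|w\|\|g\|$. By Lemma \ref{lem:contact},
\begin{equation}\label{eq:crude}
\|\Psi[w,g]\|_{-1}\le(Cn)^{Cn}\sqrt{\log t}\,\|w\|\|g\|\qquad\text{if }w\in\cK.
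\end{equation}
This crude bound suffices whenever $g$ carries a factor $\eps$. For the main terms we need polynomial dependence on $n$.

\begin{proposition}[The second-order Boltzmann--Gibbs principle]\label{prop:BG}
Let $w$ and $\beta$ be as in Lemma \ref{lem:algebra}(b), and let $\hat g$ be supported in $\{\max_i|k_i|\le2\delta\}$. Let $\tilde g$ be the slow kernel with Fourier transform
\[
\hat g(k_1+k_2,k_3,\dots,k_{n+1})\,\mathbf 1_{|k_1-k_2|\le4\delta},
\]
where momenta are added in $\R^2$. Then
\[
\|\Psi[w,g]-\beta\Phi(\tilde g)\|_{-1}\le Cn^C(1+|\beta|m)\|g\|,
\]
with $C$ depending on $w$.
\end{proposition}
\begin{proof}
Decompose $w$ by Lemma \ref{lem:algebra}(b). By \eqref{eq:local} and \eqref{eq:Phi}, the part $w^0$ contributes at most $C\|g\|$.

Consider next a monomial $w'$ on sites $o_1,\dots,o_p\in\Lambda$, with $p\ge2$. Let $\bar g$ be the kernel that equals $g(x,y)$ at $(x+o_1,\dots,x+o_p,y)$ and vanishes elsewhere. Let $B$ be the set of such points at which the coordinates of $y$ are distinct and lie outside $x+\Lambda$. By \eqref{eq:slow}, \eqref{eq:crude} and \eqref{eq:tied}, with the appropriate labels $a$,
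\[
\|\Psi[w',g]-I_a(\bar g\mathbf 1_B)\|_{-1}+\|\bar g\mathbf 1_{B^c}\|_{-1}\le\eps\|g\|.
\]
If $p\ge3$, then $\|\bar g\|_{-1}\le Cn^C\|g\|$ by \eqref{eq:tied}. Lemma \ref{lem:free} now bounds the contribution of $w^3$.

Finally let $w'=\phi_1(\eta_0)\phi_1(\eta_{e_1})$. Since $\tilde g$ is slow, we also have
\[
\|\Phi(\tilde g)-I(\tilde g)\|_{-1}+\|\tilde g\mathbf 1_{\cS^c}\|_{-1}\le\eps\|g\|.
\]
By Lemma \ref{lem:free}, it remains to bound $\|\bar g-\tilde g\|_{-1}$. The transform of $\bar g$ is $e^{-ik_2\cdot e_1}\hat g(k_1+k_2,k_3,\dots)$, with the sum taken on the torus. On $\{|k_1|,|k_2|\le2\delta\}$ the two transforms differ by $O(\delta)|\hat g|$, which contributes $\eps\|g\|$. Elsewhere $|k|^2\ge C^{-1}(\delta^2+|k_1|^2)$. Integrating over $k_1$ with $k_1+k_2$ fixed, this region contributes at most $Cn\log(1/\delta)\|g\|^2=Cnm^2\|g\|^2$ to the squared norm.
\end{proof}

\subsection{Reduction to the Burgers Generator}
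We now identify kernels with their Fourier transforms, viewed as functions on $(\R^2)^n$ supported near the origin. For $q\in\R^2$, write
\[
k^q=(k_1/2+q,\,k_1/2-q,\,k_2,\dots,k_n).
\]
For $f\in\cF_n$ and $g\in\cF_{n+1}$, define $A_+f\in\cF_{n+1}$ and $A_-g\in\cF_n$ as the symmetrizations of
\begin{equation}\label{eq:A}
k^q\mapsto\frac{ib}2\,nk_1^\pl f(k)\mathbf 1_{|q|\le2\delta},\qquad
k\mapsto\frac{ib}2\,n(n+1)k_1^\pl\int_{|q|\le2\delta}g(k^q)\,dq.
\end{equation}
We set $A_-=0$ on $\cF_1$, so that $A_-=-A_+^*$. Let $T$ be multiplication by $iv\cdot\sum_ik_i$, and let
\[
\cL=-D_\perp|k^\perp|^2+A_++A_-.
\]
Finally, put
\[
\Theta=\begin{cases}(\log t)^{-1/30}&\text{if the process is transversally gradient},\\1&\text{otherwise}.\end{cases}
\]

\begin{proposition}\label{prop:reduction}
Let $f\in\cF_n$ be supported in $\{\max_i|k_i|\le2\delta\}$. Then $\Phi(f)$ is in the domain of $L$, and
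\[
\|L\Phi(f)-\Phi((T+\cL)f)\|_{-1}\le Cn^C\big(m\|f\|_\pl+\Theta\|f\|_\nabla\big).
\]
The same holds for $\hat L$ with $\Theta=1$ and with $T,A_\pm$ replaced by $-T,-A_\pm$.
\end{proposition}
\begin{proof}
Take the part of degree $n$ in \eqref{eq:exact} and polarize. This gives a formula for $L\Phi(f)$ when $f\in\cF_n$ has finite support in space. Every term is bounded from $\cF_n$ to $L^2(\nu_\rho)$. Since the generator is closed, the formula extends to all of $\cF_n$.

\emph{The first sum in \eqref{eq:exact}.} It gives $\sum_{p\le n}\Phi(\Omega_pf)$, where $\Omega_pf$ is the symmetrization of
\[
(K,k_{p+1},\dots,k_n)\mapsto\frac{n!}{(n-p)!}\int_{k_1+\dots+k_p=K}\omega_p(k_1,\dots,k_p)f(k).
\]
These kernels are slow, so \eqref{eq:Phi} applies. By Proposition \ref{prop:exact}(b),
\[
\|(\Omega_1-T+D_\perp|k^\perp|^2)f\|_{-1}\le C\|f\|_\pl+\eps\|f\|_\nabla.
\]
In $\Omega_2-A_-$, and in $\Omega_p$ for $p\ge3$, the factor $|K|$ cancels the weight of the norm $\|\cdot\|_{-1}$. We apply the Cauchy--Schwarz inequality to the integral. For $p=2$ we use the extra factor $|k_1|+|k_2|$ and the volume $O(\delta^2)$ of the domain. For $p\ge3$ we use
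\[
\iint_{|k_1|,|k_2|\le2\delta}\frac{dk_1\,dk_2}{|k_1|^2+|k_2|^2}\le C\delta^2.
\]
In both cases the norm is at most $\eps\|f\|_\nabla$.

\emph{The nonlinear part of $\mathsf r$.} Its part of degree $p\ge2$ vanishes on constants. It is therefore a sum of terms $(z_{y_1}-z_0)z_{y_2}\cdots z_{y_p}\,w'$, with $w'\in\cK$ of total norm at most $C^p$. Each term gives $\Psi[w',g]$, where
\[
g(x,\cdot)=\frac{n!}{(n-p)!}\big(f(x+y_1,x+y_2,\dots,x+y_p,\cdot)-f(x,x+y_2,\dots,x+y_p,\cdot)\big).
\]
By \eqref{eq:slow}, $\|g\|\le\eps\|f\|_\nabla$. By \eqref{eq:crude}, these terms contribute $\eps\|f\|_\nabla$.

\emph{The linear part of $\mathsf r$.} It gives $\sum_y\Psi[QL_0\phi_1(\eta_y),ne^{ik_1\cdot y}f]$. We have
\[
\sum_yL_0\phi_1(\eta_y)=0,\qquad\sum_yy\,L_0\phi_1(\eta_y)=W/\sqrt\chi,\qquad e^{ik_1\cdot y}=1+ik_1\cdot y+O(\delta|k_1|).
\]
Put $w=QW/\sqrt\chi$. Up to an error $\eps\|f\|_\nabla$, again by \eqref{eq:crude}, we obtain
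\[
\Psi[w^\pl,ink_1^\pl f]+\Psi[w^\perp,ink_1^\perp f].
\]
Since $Q$ removes exactly the terms of order zero and one in $s$ from the expectation,
\[
E_{\rho+\sqrt\chi s}[w]=\tfrac b2s^2e_\pl+O(s^3).
\]
By Proposition \ref{prop:BG} with $\beta=b/2$, the first term is $\Phi(A_+f)$ up to $Cn^Cm\|f\|_\pl$. By the same proposition with $\beta=0$, the second has norm at most $Cn^C\|f\|_\nabla$.

In the transversally gradient case, $w^\perp=\sum_i(\tau_{e_i}h_i'-h_i')$ with $h_i'=Qh_i/\sqrt\chi\in\cK$. Sum by parts in $x$. The difference falls either on the kernel, which gains a factor $O(\delta)$, or on the indicator of $(x+\Lambda)^c$, which gains a factor $\eps$ by \eqref{eq:slow}. The second term is then an element of $\cK$ with $L^2$-norm at most $\eps\|f\|_\nabla$, and Lemma \ref{lem:contact} applies. The assertion for $\hat L$ follows from Lemma \ref{lem:gradient}.
\end{proof}

\section{Construction of the Corrector}\label{sec:corrector}
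Put
\[
H(k)=D_\perp|k^\perp|^2+D_\pl(t)|k^\pl|^2,\qquad\|f\|_H=\|H^{1/2}f\|.
\]
Fix $n_0\ge1$ and $M\ge1$, on which constants may now depend. Call $f\in\cF_{n_0}$ \emph{admissible} if it is supported in $\{tH\le M\}$ and, when $n_0\ge2$, also in $\{|k|^2\ge\lambda\}$. We will add to $f$ a correction, small in $L^2$, on which $\cL$ acts approximately as $-H$.

Define the diffusivity at momentum scale $s$, and the corresponding energy of a pair, by
\[
\Gamma(s)=\Big(1+\frac{3b^2}{16\pi\sqrt{D_\perp}}\log^+\frac\delta s\Big)^{2/3},\qquad
h(q)=2D_\perp(q^\perp)^2+2\Gamma(|q|)(q^\pl)^2.
\]
For $s<\delta$ we have $-s\Gamma'(s)=b^2/(8\pi\sqrt{D_\perp\Gamma(s)})$. Also
\[
\int_0^{2\pi}\frac{d\vartheta}{D_\perp\sin^2\vartheta+\Gamma\cos^2\vartheta}=\frac{2\pi}{\sqrt{D_\perp\Gamma}}.
\]
Using this formula and its derivative in $\Gamma$, we get, for $r,\alpha>0$,
\begin{equation}\label{eq:integrals}
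\frac{b^2}2\int_{r\le|q|\le\delta}\frac{dq}{h(q)}=\Gamma(r)-1,\qquad
\frac{b^2}2\int_{r\le|q|\le\delta}\frac{2(q^\pl)^2\Gamma(|q|)^\alpha}{h(q)^2}\,dq=\frac{\Gamma(r)^\alpha-1}{2\alpha}.
\end{equation}

Let $r(k)=\delta^{-1}\max(|k|,t^{-1/2})$. Define $A_\pm^\sharp$ by restricting \eqref{eq:A} to $r(k)\le|q|\le\delta$, and put $A_\pm^\flat=A_\pm-A_\pm^\sharp$. In the range of $A_+^\sharp$, the two new momenta are much larger than all the others. Hence the $\binom{n+1}2$ terms of the symmetrization have disjoint supports, and $q$ is determined up to sign at each point of the support. We can therefore define
\[
u_{n_0}=f,\qquad u_{n+1}=h(q)^{-1}A_+^\sharp u_n,\qquad\cU f=\sum_{n=n_0}^Nu_n,\qquad N=10m.
\]
All momenta in these kernels have size at most $2\delta$. The map $\cU$ is linear and commutes with $T$.

\begin{lemma}\label{lem:energy}
For admissible $f$ and $n_0\le n\le N+1$,
\[
\|u_n\|_\nabla^2\le C2^{-n}\|f\|_H^2,\qquad\|u_n\|_\pl^2\le C(\log t)^{-1/3}\|f\|_H^2.
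\]
\end{lemma}
\begin{proof}
Since the supports are disjoint, for any even function $\varpi\ge0$ we have
\begin{equation}\label{eq:step}
(n+1)!\int\varpi(q)|u_{n+1}|^2=n!\int|k^\pl|^2|u_n(k)|^2\bigg(\frac{b^2}2\int_{r(k)\le|q|\le\delta}\frac{\varpi(q)}{h(q)^2}\,dq\bigg)dk.
\end{equation}
At a point $k'$ of the support of $u_{n+1}$,
\begin{equation}\label{eq:child}
|k'^\pl|^2=2(q^\pl)^2+O(\delta^2|q|^2),\quad|k'^\perp|^2=2(q^\perp)^2+O(\delta^2|q|^2),\quad0\le\Gamma(|q|)-\Gamma(r(k'))\le Cm^2.
\end{equation}
Put $E_n(\alpha)=n!\int|k^\pl|^2\Gamma(r(k))^\alpha|u_n|^2$. Apply \eqref{eq:step} with $\varpi=h$ and with $\varpi=2(q^\pl)^2\Gamma(|q|)^\alpha$. By \eqref{eq:integrals} and \eqref{eq:child}, for $\alpha\in\{1/2,1\}$,
\[
\|u_{n+1}\|_\nabla^2\le CE_n(1),\qquad E_{n+1}(\alpha)\le\frac1{2\alpha}E_n(\alpha)+\eps E_n(1).
\]
On the support of $f$ we have $\log(\delta/r(k))=\frac12\log t+O(m^2)$, so \eqref{eq:constants} gives
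\begin{equation}\label{eq:top}
\Gamma(r(k))=D_\pl(t)+O(m^2).
\end{equation}
Hence $E_{n_0}(\alpha)\le CD_\pl(t)^{\alpha-1}\|f\|_H^2$. The recursion with $\alpha=1$ gives the first claim. With $\alpha=1/2$ it gives the second, because $\|u_n\|_\pl^2\le E_n(1/2)$.
\end{proof}

\begin{lemma}\label{lem:fock}
For admissible $f$, each component of $\cL\cU f+Hf$ has norm $\|\cdot\|_{-1}$ at most $Cm^C(\log t)^{-1/24}\|f\|_H$.
\end{lemma}
\begin{proof}
Disjointness of the supports and \eqref{eq:integrals} give
\[
A_+^\sharp u_n=h(q)u_{n+1},\qquad A_-^\sharp u_{n+1}=-\big(\Gamma(r(k))-1\big)|k^\pl|^2u_n.
\]
Also $A_-^\sharp f=0$, since $|k|\le Ct^{-1/2}$ on the support of $f$.

We first omit $A^\flat_\pm$. In degree $n_0<n<N$ we obtain
\[
\Big(h(q)-D_\perp|k^\perp|^2-\big(\Gamma(r(k))-1\big)|k^\pl|^2\Big)u_n.
\]
By \eqref{eq:child}, its norm is at most $Cm^2\|u_n\|_\pl+\eps\|u_n\|_\nabla$. In degree $n_0$, \eqref{eq:top} gives the bound $Cm^2\|f\|_\pl$. The truncation adds terms in degrees $N$ and $N+1$, of norm at most
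\[
C\log t\,(\|u_N\|_\nabla+\|u_{N+1}\|_\nabla)\le C(\log t)^{-2}\|f\|_H.
\]

It remains to treat $A_\pm^\flat$. There $q$ lies in $\{|q|<r(k)\}\cup\{\delta<|q|\le2\delta\}$, and $r(k)^2\le\delta^{-3}(\lambda+|k|^2)$. In polar coordinates, the integrals over this set of
\[
\frac1{\lambda+|k|^2+|q|^2}\qquad\text{and}\qquad\frac1{(\lambda+|k|^2+|q|^2)^{3/4}|q^\pl|^{1/2}}
\]
are both at most $Cm^2$. Symmetrization does not increase a norm with a symmetric weight. So, with $\varpi(k)=(\lambda+|k|^2)^{3/4}|k^\pl|^{1/2}$, every $g\in\cF_n$ satisfies
\[
\|A_+^\flat g\|_{-1}+\|\varpi^{-1/2}A_+^\flat g\|\le Cnm\|g\|_\pl.
\]
For $n\ge2$, the kernel $u_n$ is supported in $\{|k|^2\ge\lambda\}$. Duality and H\"older's inequality then give
\[
\|A_-^\flat u_n\|_{-1}\le Cnm\|\varpi^{1/2}u_n\|\le Cnm\|u_n\|_\nabla^{3/4}\|u_n\|_\pl^{1/4}.
\]
Lemma \ref{lem:energy} completes the proof.
\end{proof}

We now return to the lattice gas.

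\begin{proposition}\label{prop:corrector}
For admissible $f$,
\begin{align}
\|\Phi(\cU f)-\Phi(f)\|&\le\eps\sqrt t\,\|f\|_H,\label{eq:small}\\
\|L\Phi(\cU f)-\Phi(T\cU f)+\Phi(Hf)\|_{-1}&\le C\Theta\|f\|_H.\label{eq:main}
\end{align}
If $n_0=1$ and $\cU^{\mathrm{ev}}f$ is the sum of the terms of even degree, then $\|\Phi(\cU^{\mathrm{ev}}f)\|\le\eps\sqrt t\|f\|_H$ and
\begin{equation}\label{eq:even}
\|\hat L\Phi(\cU^{\mathrm{ev}}f)+\Phi(T\cU^{\mathrm{ev}}f)-\Phi(Hf)\|_{-1}\le C\|f\|_H.
\end{equation}
\end{proposition}
\begin{proof}
For $n>n_0$, the kernel $u_n$ is supported in $\{|k|\ge\delta^{-1}t^{-1/2}\}$, so $\|u_n\|\le\delta\sqrt t\|u_n\|_\nabla$. Together with \eqref{eq:Phi}, this gives both $L^2$-bounds.

Apply Proposition \ref{prop:reduction} to each $u_n$. By Lemma \ref{lem:energy}, the errors add up to at most
\[
C\Big(m^C(\log t)^{-1/6}+\Theta\sum_nn^C2^{-n/2}\Big)\|f\|_H\le C\Theta\|f\|_H.
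\]
Now \eqref{eq:main} follows from Lemma \ref{lem:fock} and \eqref{eq:Phi}.

For \eqref{eq:even}, take the components of odd degree in Lemma \ref{lem:fock}. Up to the error stated there,
\[
-(A_++A_-)\cU^{\mathrm{ev}}f=Hf-D_\perp|k^\perp|^2(\cU f-\cU^{\mathrm{ev}}f).
\]
Use Proposition \ref{prop:reduction} for $\hat L$, and note that
\[
\sum_n\|\Phi(|k^\perp|^2u_n)\|_{-1}\le C\sum_nn^3\|u_n\|_\nabla\le C\|f\|_H.\qedhere
\]
\end{proof}

\section{Estimates on the Diffusivity}\label{sec:diff}
\subsection{Approximation of the Semigroup}
\begin{lemma}\label{lem:semigroup}
For admissible $f$, set $f_s=e^{s(T-H)}f$, $U_s=\Phi(\cU f_s)$ and $Z_s=P_s\Phi(f)-U_s$. Then
\[
\sup_{s\le Mt}\|Z_s\|^2+\int_0^{Mt}\cE(Z_s)\,ds\le C\Theta^2t\|f\|_H^2.
\]
\end{lemma}
\begin{proof}
Let $R_s$ be the function estimated in \eqref{eq:main}, with $f_s$ in place of $f$. Then
\[
\partial_sZ_s=LZ_s+R_s+\Phi\big((\cU-1)Hf_s\big).
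\]
The kernel $Hf_s$ is admissible and $\|Hf_s\|_H\le Mt^{-1}\|f\|_H$. By \eqref{eq:small}, the last term has $L^2$-norm at most $\eps t^{-1/2}\|f\|_H$. Taking the inner product with $Z_s$ and using Young's inequality, we obtain
\[
\partial_s\|Z_s\|^2+\cE(Z_s)\le Ct^{-1}\|Z_s\|^2+C\Theta^2\|f\|_H^2.
\]
Since $\|Z_0\|\le\eps\sqrt t\|f\|_H$, Gr\"onwall's inequality gives the claim.
\end{proof}

\subsection{Upper Bound and Exact Asymptotics}
Fix a large $t$ and a unit vector $\theta$. Let $f\in\cF_1$ have norm one and be supported in the ball of radius $\sigma^2$ around $\sigma\theta$. We let $\sigma\to0$ with $t$ fixed. In the rest of this section, the constants in $O(\sigma^p)$ may depend on $t$. For small $\sigma$, the kernel $f$ is admissible with $n_0=M=1$, and
\[
\mathfrak h^2:=\|f\|_H^2=\sigma^2H(\theta)+O(\sigma^3).
\]

Put $F=\Phi(f)$, $F_s=\Phi(e^{sT}f)$ and
\[
V(s)=\mathbb E\big|F(\eta(s))-F_s(\eta(0))\big|^2.
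\]
By finite speed of propagation, $S(\cdot,t)$ decays exponentially. By conservation, $\sum_xS(x,t)=\chi$. Therefore
\begin{equation}\label{eq:VD}
V(t)=\frac2\chi\int|f(k)|^2\sum_x\big(1-\cos(k\cdot(x-vt))\big)S(x,t)\,dk=2t\sigma^2\,\theta\cdot D(t)\theta+O(\sigma^3).
\end{equation}
On the other hand, conditioning on $\eta(0)$ gives
\begin{equation}\label{eq:V}
V(s)=\|P_sF-F_s\|^2+2\int_0^s\cE(P_{s'}F)\,ds'.
\end{equation}

We compute $\cE(U_s)$ for $s\le t$ from the identity $LU_s=\Phi(T\cU f_s)-\Phi(Hf_s)+R_s$. The map $\Phi$ is an isometry on $\cF_1$, and $\Phi(\cF_1)$ is orthogonal to $\Phi(\cF_n)$ for $n\ge2$. Using also \eqref{eq:small}, we find
\[
\mathrm{Re}\langle U_s,\Phi(T\cU f_s)\rangle=O(\sigma^3),\qquad\langle U_s,\Phi(Hf_s)\rangle=\mathfrak h^2+O(\sigma^3),\qquad\lambda\|QU_s\|^2\le\eps\mathfrak h^2.
\]
For small $\sigma$, \eqref{eq:main} thus gives $|\cE(U_s)-\mathfrak h^2|\le C\Theta\mathfrak h(\cE(U_s)^{1/2}+\mathfrak h)$, that is,
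\[
|\cE(U_s)^{1/2}-\mathfrak h|\le C\Theta\mathfrak h.
\]
Moreover, $\|U_s-F_s\|\le\eps\sqrt t\,\mathfrak h+O(\sigma^2)$. Substitute $P_sF=U_s+Z_s$ in \eqref{eq:V}. By Lemma \ref{lem:semigroup} and the triangle inequality,
\begin{equation}\label{eq:Vbound}
\big|\sqrt{V(s)}-\sqrt{2s}\,\mathfrak h\big|\le C\Theta\sqrt t\,\mathfrak h,\qquad s\le t.
\end{equation}
Take $s=t$, divide by $\sigma$ and let $\sigma\to0$. By \eqref{eq:VD},
\[
\big|\sqrt{\theta\cdot D(t)\theta}-\sqrt{H(\theta)}\big|\le C\Theta\sqrt{H(\theta)}.
\]
This proves the upper bound in Theorem \ref{thm:order} and Theorem \ref{thm:limit}(i).

\subsection{Lower Bound}
Put $Y_s=\Phi(\cU^{\mathrm{ev}}e^{sT}f)$. By \eqref{eq:even},
\[
\frac d{ds}\langle Y_s,P_sF\rangle=\langle\partial_sY_s+\hat LY_s,P_sF\rangle=\langle\Phi(He^{sT}f),P_sF\rangle+\langle R_s',P_sF\rangle,
\]
where $\|R'_s\|_{-1}\le C\mathfrak h$. By \eqref{eq:V} and \eqref{eq:Vbound},
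\[
\|QP_sF\|^2\le\|P_sF-F_s\|^2\le Ct\mathfrak h^2.
\]
This bound has three consequences. First, $\langle\Phi(He^{sT}f),P_sF\rangle=\mathfrak h^2+O(\sigma^3)$. Second, since $Y_s=QY_s$, we have $|\langle Y_s,P_sF\rangle|\le\eps t\mathfrak h^2$. Third, $\|P_sF\|_1^2\le\cE(P_sF)+C\delta\mathfrak h^2$.

Integrating over $[0,t]$ and using \eqref{eq:V}, we obtain
\[
t\mathfrak h^2\le\eps t\mathfrak h^2+C\mathfrak h\sqrt{tV(t)}+O(\sigma^3).
\]
Hence $V(t)\ge C^{-1}t\mathfrak h^2$ for large $t$ and small $\sigma$. By \eqref{eq:VD}, $\theta\cdot D(t)\theta\ge C^{-1}H(\theta)$. This completes the proof of Theorem \ref{thm:order}.\qed

\section{Identification of the Limit}\label{sec:limit}
It remains to prove Theorem \ref{thm:limit}(ii), where $\Theta\to0$. The variance of $\mathcal Y_s^t(\varphi)$ tends to $\|\varphi\|_{L^2}^2$. By density, we may assume that $\hat\varphi\in C_c^\infty(\R^2\setminus\{0\})$. This class of test functions is linear and is preserved by the heat semigroup. Set
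\[
z(s,\varphi)_x=(\det M_t)^{-1/2}\varphi\big(M_t^{-1}(x-vts)\big).
\]
For large $t$, its Fourier transform is $(\det M_t)^{1/2}e^{-itsv\cdot k}\hat\varphi(M_tk)$. Since $tH(k)=|M_tk|^2$, each fixed tensor power of $z(s,\varphi)$ is admissible for a suitable $M$. Moreover, for $0\le s'\le s$,
\[
e^{t(s-s')(T-H)}z(s,\varphi)=z(s',\varphi'),\qquad\varphi'=e^{(s-s')\Delta}\varphi.
\]
Write $z=z(s,\varphi)$ and $z'=z(s',\varphi')$. Lemma \ref{lem:semigroup} and \eqref{eq:small} give, for every fixed $n$,
\begin{equation}\label{eq:poly}
\big\|P_{t(s-s')}\Phi(z^{\otimes n})-\Phi(z'^{\otimes n})\big\|\longrightarrow0.
\end{equation}

Since $\|z\|_\infty\to0$, the function $\cR_{\zeta z}$ is defined and analytic for complex $|\zeta|\le2$ when $t$ is large. By independence, $\|\cR_{\zeta z}\|^2\le\exp(C\sum_xz_x^2)\le C$. Cauchy's estimate gives $\|\Phi(z^{\otimes n})\|/n!\le C2^{-n}$, uniformly in $t$, and likewise for $z'$. We may therefore multiply by $i^n/n!$ in \eqref{eq:poly} and sum over $n$, which yields
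\[
\|P_{t(s-s')}\cR_{iz}-\cR_{iz'}\|\longrightarrow0.
\]

Expanding the logarithm of each factor,
\[
\cR_{iz}=\exp\Big(i\sum_xz_x\phi_1(\eta_x)+\sum_xz_x^2\big(\tfrac12\phi_1^2-\mathfrak e_2\big)(\eta_x)+o(1)\Big).
\]
The second sum is bounded and converges in probability to $\frac12\|\varphi\|_{L^2}^2$. By the Markov property,
\[
\mathbb E\big[e^{i\mathcal Y^t_s(\varphi)}\,\big|\,\eta(u),\ u\le ts'\big]-\exp\Big(i\mathcal Y^t_{s'}(\varphi')-\tfrac12\big(\|\varphi\|_{L^2}^2-\|\varphi'\|_{L^2}^2\big)\Big)\longrightarrow0
\]
in $L^2$. The exponential is the conditional characteristic function of the limiting equation. Finally, $\mathcal Y_0^t$ converges to white noise by the central limit theorem. Induction on the number of times now gives convergence of all joint characteristic functions, and Theorem \ref{thm:limit} follows.\qed

\end{document}
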